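\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Rational points on the quadratic twists of a dihedral quartic}
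\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact order of magnitude of the number of square-free $|d|\le X$ for which $dy^2=f(x)$ has a rational point, when $f$ is a general quartic with dihedral Galois group and the root numbers allow rank one. It is
$X(\log X)^{-(13-2\sqrt2)/16}(\log\log X)^{-1/2}$.
For even dihedral quartics, such as that of Lind and Reichardt, it is $X(\log X)^{-3/4}$. In both cases almost all locally soluble twists violate the Hasse principle. The lower bounds use the recently announced $2$-converse theorem. The upper bounds, and both bounds for the twists that survive all descents, do not.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\in\Z[x]$ be an irreducible quartic whose splitting field $L$ has dihedral Galois group of order $8$. For a square-free integer $d$, let $C_d$ be the curve of genus one with affine equation
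\[dy^2=f(x).\]
Its Jacobian is the quadratic twist $E^{(d)}$ of the Jacobian $E$ of $C_1$. Up to a constant, $f$ is a product $q\bar q$ of conjugate monic quadratics over a unique quadratic field $\Q(\sqrt m)$. If $\Delta$ is the discriminant of $f$, the quadratic subfields of $L$ are generated by $\sqrt m$, $\sqrt\Delta$ and $\sqrt{m\Delta}$.

The curve $E$ has exactly one rational point $T$ of order $2$, and $\Q(E[2])=\Q(\sqrt\Delta)$. Put $E'=E/\langle T\rangle$ and write $\Q(E'[2])=\Q(\sqrt{\Delta'})$. One may take for $\Delta'$ the resultant of $q$ and $\bar q$ (see Section \ref{examples}).

\begin{defn}
We say that $f$ is of \textbf{type I} if $\sqrt{\Delta'}\notin L$, and of \textbf{type II} if $\Q(\sqrt{\Delta'})=\Q(\sqrt m)$.
\end{defn}

Type I is the general case, and every even dihedral quartic is of type II. We assume from now on that $f$ is of one of these types. Then $E(\Q)[2]$ and $E'(\Q)[2]$ both have order $2$, which is Condition (Tor) of Shu and Zhai \cite{SZ}.

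Let $N_f(X)$ be the number of square-free $d$ with $|d|\le X$ and $C_d(\Q)\neq\emptyset$. Let $N_f^{\rm loc}(X)$ be the number for which $C_d$ is \emph{locally soluble}, that is, has a point over every completion of $\Q$. The second quantity is well understood: $N_f^{\rm loc}(X)\asymp X(\log X)^{-5/8}$ (see \cite{No}, or Lemma \ref{count}). Our aim is to determine the first. We need the following parity condition.
\[\text{Some locally soluble $C_d$ has a Jacobian of root number $-1$.}\leqno{\rm(Par)}\]
It holds whenever $f$ has a real root (Proposition \ref{realroot}). When it fails, the problem becomes one about twists of Selmer corank at least $2$. Put
\[
\Theta(X)=
\begin{cases}
\dfrac{X}{(\log X)^{(13-2\sqrt2)/16}\sqrt{\log\log X}}&\text{if $f$ is of type I,}\\[3ex]
\dfrac{X}{(\log X)^{3/4}}&\text{if $f$ is of type II.}
\end{cases}
\]

\begin{thm}\label{main1}
If $f$ satisfies {\rm(Par)}, then $N_f(X)\asymp\Theta(X)$ as $X\to\infty$.
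\end{thm}

\begin{coro}\label{cor}
Almost all locally soluble curves $C_d$ violate the Hasse principle. Under {\rm(Par)}, the proportion $N_f(X)/N_f^{\rm loc}(X)$ has exact order
\[(\log X)^{-(3-2\sqrt2)/16}(\log\log X)^{-1/2}\ \text{ in type I,}\qquad(\log X)^{-1/8}\ \text{ in type II.}\]
\end{coro}

The lower bound in Theorem \ref{main1} depends on one result that is so far available only as a preprint. This is the $2$-converse theorem of \cite{OAI}: \emph{if an elliptic curve over $\Q$ has $2^\infty$-Selmer corank $0$ or $1$, then its analytic and Mordell--Weil ranks equal this corank, and its Shafarevich--Tate group is finite.} What we prove here is the following theorem, which is independent of \cite{OAI}.

\begin{thm}\label{main2}
Consider the square-free $|d|\le X$ for which $C_d$ is locally soluble.
\begin{enumerate}
\item[(i)] The number for which $[C_d]\in2\Sha(E^{(d)})$ is $\ll\Theta(X)$.
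\item[(ii)] Under {\rm(Par)}, there are $\gg\Theta(X)$ for which $\Sel_{2^\infty}(E^{(d)})$ has corank $1$ and $[C_d]$ lies in the maximal divisible subgroup of $\Sha(E^{(d)})$.
\end{enumerate}
\end{thm}

Theorem \ref{main1} follows at once. A curve with a rational point has $[C_d]=0$, so it is counted in (i). For the twists in (ii), the $2$-converse theorem makes $\Sha(E^{(d)})$ finite, so $[C_d]=0$.

Heegner \cite{He} and Birch \cite{Bi} constructed rational points on twists by suitable primes. Shu and Zhai \cite{SZ}, following Tian \cite{Ti}, allowed any number of admissible prime factors. They obtained $\gg X(\log X)^{-3/4}$ twists of rank one for a class of curves satisfying (Tor). Goldfeld's conjecture itself now follows from \cite{Sm25} and \cite{OAI}. That conjecture gives no information on $N_f(X)$, because the locally soluble twists have density zero, and because the rank does not tell us which $2$-covering carries the generator.

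The Hasse principle for twists of a fixed quartic was studied by \c Ciperiani and Ozman \cite{CO}. The closest result to ours is due to Bartel and Morgan \cite{BM}. They treat Galois groups contained in the Klein four-group. Under certain hypotheses, including a finiteness assumption on $\Sha$, they show that a positive proportion of the locally soluble twists have rational points. Likewise, Bhargava \cite{Bh} conjectures that a quarter of all locally soluble curves $y^2=f(x)$ have one. For the analogous question on the negative Pell equation, Koymans and Pagano \cite{KP} determined the proportion, which is again positive. Theorem \ref{main1} shows that dihedral twist families behave differently.

Here is the source of the irrational exponent. Two sets of primes $\cP_+$ and $\cP_-$ change the Tamagawa ratio of $E^{(d)}\to E'^{(d)}$ in opposite directions, as in \cite{KL}. Suppose that $d$ has $j$ more prime factors in $\cP_+$ than in $\cP_-$. We show that $C_d$ then survives a second descent with probability $\ll\min(1,2^{-j})$. In type I, local solubility leaves these sets with densities $1/8$ and $1/16$. The soluble twists therefore come mostly from the atypical $d$ with $j$ bounded. The exponent arises from the minimum of $t/8+1/(16t)$, which is $\sqrt2/8$.

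The proof varies one prime factor of $d$ at a time. That the Cassels--Tate pairing then changes by a R\'edei symbol is an idea of Smith \cite{Sm16}, developed further by Morgan \cite{Mo19,Mo23}. We give a direct proof of the formula that we need. The decomposition of the integers into boxes also comes from Smith's work \cite{Sm22}. The large sieve argument follows Linnik, in the form given by Duke and Kowalski \cite{DK}.

We do not obtain an asymptotic formula. Nor do we treat the remaining special dihedral quartics, for which $\Delta'$ is $1$, $\Delta$ or $m\Delta$ modulo squares. Implied constants may depend on $f$, and we do not claim that they are effective.

\section{The arithmetic of the curves $C_d$}

\subsection{Local solubility and four sets of primes}
Fix a finite set $\Sigma$ of places containing $\infty$, $2$, the bad primes of $E$ and the primes ramified in $L$. For $a\in\Q^\times$, let $\chi_a:G_\Q\to\F_2$ be the character of $\Q(\sqrt a)$. We identify $E^{(d)}[2]$ with $V=E[2]$, and $\mu_2$ with $\F_2$. The inclusion of $\langle T\rangle$ and the Weil pairing with $T$ give an exact sequence
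\begin{equation}\label{seq}
1\to\langle\Delta\rangle\to\Q^\times/\Q^{\times2}\xrightarrow{\ \iota\ }H^1(\Q,V)\xrightarrow{\ \nu\ }\Q^\times/\Q^{\times2},
\end{equation}
and similarly over each $\Q_v$.

Let $\delta_d$ be the Kummer map of $E^{(d)}$, and let $\cK_v(d)\subset H^1(\Q_v,V)$ be its local image. On Galois-invariant points $e\in V$, globally or locally, we have $\delta_d(e)=\delta_1(e)+\chi_d\cup e$. Put $\tau_d=\delta_d(T)$. Then
\begin{equation}\label{tau}
\tau_d=\tau_1+\iota(d),\qquad\nu(\tau_d)=\Delta'.
\end{equation}
In particular $\tau_d\ne0$, so $E^{(d)}(\Q)[2^\infty]=\langle T\rangle$.

The roots of $f$ form a torsor under $V$. Let $\alpha\in H^1(\Q,V)$ be its class. For every $d$, the image of $\alpha$ in $H^1(\Q,E^{(d)})$ is $[C_d]$. Thus $C_d(\Q_v)\neq\emptyset$ if and only if $\alpha\in\cK_v(d)$. The quotient of the torsor by $T$ is the set $\{q,\bar q\}$, so $\nu(\alpha)=m$.

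Let $\cP$ be the set of primes $p\notin\Sigma$ for which $f$ has a root in $\Q_p$. It consists of the primes that split completely in $L$ and those whose Frobenius is a transposition. The latter are characterized by $\leg\Delta p=-1$ and $\leg mp=1$.

\begin{lem}\label{local}
Let $p\notin\Sigma$. If $p\nmid d$, then $\cK_p(d)$ is the unramified subgroup, and $C_d(\Q_p)\ne\emptyset$. If $p\mid d$, then $\cK_p(d)=\delta_d(V(\Q_p))$, and its non-zero elements are ramified. In this case $C_d(\Q_p)\ne\emptyset$ if and only if $p\in\cP$.
\end{lem}
\begin{proof}
The class $\alpha$ is unramified at $p$, so the first assertion is standard. If $p\mid d$, inertia acts on $E^{(d)}[2^\infty]$ through $\pm1$, non-trivially. Hence $E^{(d)}(\Q_p)\otimes\F_2$ is generated by $V(\Q_p)$. The formula for $\delta_d(e)$ shows that it is ramified when $e\ne0$. So $\alpha\in\cK_p(d)$ if and only if $\alpha$ is trivial at $p$.
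\end{proof}

Put $W_v=\iota^{-1}(\cK_v(d))$ and $W'_v=\nu(\cK_v(d))$. These are the local conditions for descent along $E^{(d)}\to E'^{(d)}$ and its dual. They are orthogonal complements under the Hilbert symbol \cite{Ca65}. We divide $\cP$ into four sets according to the second and third columns of the following table. The densities come from Chebotarev's theorem.
\[
\begin{array}{c|cc|cc|cc}
&\leg\Delta p&\leg{\Delta'}p&\text{density, type I}&\text{density, type II}&W_p&W'_p\\[1ex]\hline
\cP_0&+&+&1/16&1/8&\langle-u_pd\rangle&\langle u_pd\rangle\\
\cP_+&-&+&1/8&1/4&\text{all}&1\\
\cP_-&+&-&1/16&0&1&\text{all}\\
\cP_a&-&-&1/8&0&\text{units}&\text{units}
\end{array}
\]
The sets of density $0$ are empty. The primes of $\cP_a$ are admissible in the sense of \cite{SZ}.

\begin{lem}\label{table}
For $p\in\cP$ dividing $d$, the groups $W_p$ and $W'_p$ are as in the table. Here $u_p$ is a unit whose square class depends only on the Frobenius of $p$ in $\Q(E[4])$.
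\end{lem}
\begin{proof}
It is enough to compute $W'_p$. By Lemma \ref{local} and \eqref{tau}, it is generated by $\Delta'$ if $\leg\Delta p=-1$. Otherwise it is generated by $\Delta'$ and $u_pd$, where $u_p=\nu(\delta_1(e))$ for a point $e\in V\smallsetminus\langle T\rangle$.
\end{proof}

\subsection{Selmer groups}
Let $S,S'\subset\Q^\times/\Q^{\times2}$ be the Selmer groups defined by the $W_v$ and the $W'_v$ respectively. Then
\[S=\iota^{-1}(\Sel_2(E^{(d)})),\qquad\nu(\Sel_2(E^{(d)}))\subset S'.\]
Write $\omega_*(d)$ for the number of prime factors of $d$ in $\cP_*$, and put $j(d)=\omega_+(d)-\omega_-(d)$. Cassels' formula \cite{Ca65} states that $|S|/|S'|=\prod_v(|W_v|/2)$. For locally soluble $C_d$ it gives
\begin{equation}\label{cassels}
\dim S-\dim S'=j(d)+O(1).
\end{equation}

Let $\langle\ ,\ \rangle_d$ be the $\F_2$-valued Cassels--Tate pairing on $\Sel_2(E^{(d)})$. By \cite{Ca62}, it is alternating, and its kernel is the image of $\Sel_4(E^{(d)})$. The kernel therefore contains $\tau_d$, and it contains $\alpha$ if $[C_d]\in2\Sha(E^{(d)})$.

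\begin{lem}\label{criterion}
Suppose that $\alpha,\tau_d$ is a basis of the kernel of $\langle\ ,\ \rangle_d$. Then $\Sel_{2^\infty}(E^{(d)})$ has corank $1$, and $[C_d]$ lies in the maximal divisible subgroup of $\Sha(E^{(d)})$.
\end{lem}
\begin{proof}
By \cite{Ca62}, the group $M=\Sel_{2^\infty}(E^{(d)})$ has the form $(\Q_2/\Z_2)^\rho\oplus M_0\oplus M_0$ with $M_0$ finite. We have $M[2]=\Sel_2(E^{(d)})/\langle\tau_d\rangle$, and the kernel of the pairing maps onto $2M[4]$. So $2M[4]$ has dimension $1$ and is generated by the image of $\alpha$. Its dimension exceeds $\rho$ by a non-negative even integer. Hence $\rho=1$, and $\alpha$ maps into the divisible part of $M$.
\end{proof}

\subsection{Variation of the Cassels--Tate pairing}
Let $d_0$ be square-free, and let $\Sigma_0$ be the union of $\Sigma$ and the primes dividing $d_0$. Let $G_{\Sigma_0}$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma_0$. Let $Y$ be a set of primes outside $\Sigma_0$, inert in $\Q(\sqrt\Delta)$, which all have the same class in $\Q_v^\times/\Q_v^{\times2}$ for every $v\in\Sigma_0$. By reciprocity, $\leg ap$ is independent of $p\in Y$ for every $\Sigma_0$-unit $a$.

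For $p\in Y$, let $Z$ be the subgroup of $\Sel_2(E^{(d_0p)})$ consisting of the classes that are trivial at $p$. If $\iota(\beta)\in Z$, we may take $\beta$ to be a $\Sigma_0$-unit. After multiplying by $\Delta$ if necessary, we may also assume that $\leg\beta p=1$.

\begin{prop}\label{variation}
The group $Z$ is independent of $p\in Y$. Let $x,\iota(\beta)\in Z$ with $\beta$ as above, and put $c=\nu(x)$. There is a continuous map $\gamma:G_{\Sigma_0}\to\F_2$ with
\begin{equation}\label{gamma}
\gamma(gh)=\gamma(g)+\gamma(h)+\chi_c(g)\chi_\beta(h),
\end{equation}
such that $\langle x,\iota(\beta)\rangle_{d_0p}+\gamma(\Frob_p)$ is independent of $p\in Y$. If $c=1$, we may take $\gamma=0$.
\end{prop}
\begin{proof}
For $p\in Y$, the map $\nu$ is injective on $H^1_{\rm ur}(\Q_p,V)=V/\langle T\rangle$. So $Z$ consists of the classes $x$ that are unramified outside $\Sigma_0$, lie in $\cK_v(d_0p)$ for $v\in\Sigma_0$, and satisfy $\leg{\nu(x)}p=1$. None of these conditions depends on $p$.

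We write $\partial$ for the coboundary, and use $x$ also for a cocycle in its class. Let $y=\chi_\beta T$, so that $x\cup y=\chi_c\cup\chi_\beta$ as cochains. This cup product is locally trivial everywhere, since the Kummer images are isotropic. The ring of $\Sigma_0$-integers has trivial class group, so $H^2(G_{\Sigma_0},\mu_2)$ injects into ${\rm Br}(\Q)$. Hence $x\cup y=\partial\gamma$ for some cochain $\gamma$ on $G_{\Sigma_0}$, which is \eqref{gamma}. When $c=1$ we choose $\gamma=0$.

We recall the Weil pairing description of $\langle x,y\rangle_d$ from \cite[\S12.2]{PS}. Choose a cochain $\tilde x$ with values in $E^{(d)}[4]$ such that $2\tilde x=x$, and a cochain $\epsilon$ with values in $\overline\Q^\times$ such that $\partial\epsilon=\partial\tilde x\cup y$. For each $v$, choose a local cocycle $x_v$ with values in $E^{(d)}[4]$, representing a Kummer class, such that $2x_v=x$. Then
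\[\langle x,y\rangle_d=\sum_v\inv_v\big((\tilde x-x_v)\cup y-\epsilon\big).\]

Take $d=d_0p$ and $d'=d_0p'$ with $p\ne p'$ in $Y$, and put $\chi=\chi_{pp'}$. The module $E^{(d')}[4]$ is $E^{(d)}[4]$ with the action multiplied by $(-1)^\chi$. Its coboundary is $\partial'w=\partial w+\chi\cup2w$. So for $d'$ we may use the same $\tilde x$, together with $\epsilon'=\epsilon+\chi\cup\gamma$. This gives
\[\langle x,y\rangle_d+\langle x,y\rangle_{d'}=\sum_v\inv_v\big((x_v-x'_v)\cup y+\chi\cup\gamma\big).\]

If $v\in\Sigma_0$, then $\chi$ is trivial at $v$. We take $x'_v=x_v$, and the term vanishes. If $v\notin\Sigma_0\cup\{p,p'\}$, every cochain in the term is unramified, so it vanishes again.

Let $v\in\{p,p'\}$. The cocycle $y$ is identically zero on the decomposition group at $v$. There $\gamma$ is an unramified character and $\chi$ is a ramified one. So the term is $\gamma(\Frob_v)$.
\end{proof}

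\section{The prime factors of the twists}

Let $\cN(X)$ be the set of square-free integers $1\le n\le X$ with all prime factors in $\cP$. Let $\cN_1(X)$ be the subset of those that are squares in $\Q_v$ for all $v\in\Sigma$. Put
\[\cL=\log\log X,\qquad X_0=\exp\big((\log X)^{1/100}\big).\]
A prime is \emph{large} if it exceeds $X_0$, and \emph{small} otherwise. We write $n_\flat$ for the product of the small prime factors of $n$.

Let $F$ be the compositum of $L$, $\Q(E[4])$ and all quadratic fields unramified outside $\Sigma$. Then $\Gal(F/\Q)$ is a $2$-group. The \emph{kind} of a prime in $\cP_0\cup\cP_-$ is its Frobenius class in $\Gal(F/\Q)$. The \emph{kind} of a prime in $\cP_+\cup\cP_a$ is its class in $\prod_{v\in\Sigma}\Q_v^\times/\Q_v^{\times2}$. In both cases the kind determines this last class, and also the set $\cP_*$ that contains the prime.

\subsection{Counting}
Let $(t,\lambda)=(1/\sqrt2,(3+2\sqrt2)/16)$ in type I, and $(t,\lambda)=(1/2,1/4)$ in type II. We call $n$ \emph{suitable} if the following hold:
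\begin{itemize}
\item $\omega(n_\flat)\le\cL/100$;
\item $n$ has at least $\cL/20$ large prime factors in each non-empty set $\cP_*$;
\item $n$ has a large prime factor of every kind.
\end{itemize}

\begin{lem}\label{count}
\begin{enumerate}
\item[(i)] Both $\#\cN(X)$ and $\#\cN_1(X)$ have order $X(\log X)^{-5/8}$.
\item[(ii)] We have $\sum_{n\in\cN(X)}\min(1,2^{-j(n)})\ll\Theta(X)$. Only $o(\Theta(X))$ elements of $\cN(X)$ have no large prime factor in $\cP_+$.
\item[(iii)] In type I, for each fixed even $J$, there are $\gg_J\Theta(X)$ suitable $n\in\cN_1(X)$ with $j(n)=J$. In type II, the sum of $2^{-j(n)}$ over suitable $n\in\cN_1(X)$ is $\gg\Theta(X)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\psi$ be a real Dirichlet character unramified outside $\Sigma$. Let $\lambda_\psi(z)$ be the mean over primes of $1_\cP(p)\psi(p)z^{j(p)}$, which is a class function on $\Gal(F/\Q)$. The series $\prod_{p\in\cP}(1+\psi(p)z^{j(p)}p^{-s})$ is the product of $\zeta(s)^{\lambda_\psi(z)}$, of complex powers of the non-trivial irreducible Artin $L$-functions of $F$, and of an Euler product that converges absolutely for ${\rm Re}\,s>1/2$. The Selberg--Delange method \cite[Chapter II.5]{Te} gives
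\begin{equation}\label{SD}
\sum_{n\in\cN(X)}\psi(n)z^{j(n)}=\big(c_\psi(z)+O(1/\log X)\big)X(\log X)^{\lambda_\psi(z)-1},
\end{equation}
uniformly for $1/2\le|z|\le1$. Here $c_\psi$ is continuous, and $c_1(z)>0$ for $z>0$.

Averaging over $\psi$ detects $\cN_1(X)$. For $z>0$, either $\psi=1$ on $\cP$ or $\lambda_\psi(z)<\lambda_1(z)$. Taking $z=1$ proves (i). In type II we have $\lambda_1(z)=1/8+z/4$. Taking $z=1/2$ shows that the sums of $2^{-j(n)}$ over $\cN(X)$ and over $\cN_1(X)$ both have order $\Theta(X)$.

In type I we have $\lambda_1(z)=3/16+z/8+1/(16z)$, so
\[\lambda_1(te^{i\vartheta})=\lambda-\tfrac{\sqrt2}{8}(1-\cos\vartheta).\]
We integrate \eqref{SD} against $e^{-iJ\vartheta}$ on the circle $z=te^{i\vartheta}$. This gives
\[\#\{n\in\cN(X):j(n)=J\}\ll2^{J/2}\Theta(X)\]
uniformly in $J$. By Laplace's method, it also gives a lower bound $\gg_J\Theta(X)$ for fixed $J$. Since $\sum_J2^{J/2}\min(1,2^{-J})$ converges, the first claim of (ii) follows.

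We next pass to $\cN_1(X)$. The equality ${\rm Re}\,\lambda_\psi(te^{i\vartheta})=\lambda$ forces $\psi(p)e^{i\vartheta j(p)}=1$ on $\cP$. In that case $\psi(n)$ is identically $1$ or identically $(-1)^{j(n)}$ on $\cN(X)$. For even $J$, such a $\psi$ contributes as much as the trivial character. Every other $\psi$ contributes less by a power of $\log X$. So the lower bound also holds in $\cN_1(X)$.

For the remaining claims we use the standard bound \cite[Chapter III.3]{Te}
\[\sum_{n\le X}\mu^2(n)g(n)\ll\frac X{\log X}\exp\Big(\sum_{p\le X}\frac{g(p)}p\Big),\]
valid for multiplicative $g\ge0$ that is bounded on primes. It shows that the number of $n\in\cN(X)$ with no large prime factor in $\cP_+$ is $\ll X(\log X)^{\kappa-1}$, with $\kappa=0.26$ in type I and $\kappa=0.13$ in type II. In both cases $\kappa<\lambda$.

Finally take $g(p)=1_\cP(p)t^{j(p)}$. Up to $O(1)$, the sum of $g(p)/p$ over the small primes is $\lambda\cL/100$. Over the large primes $p\le X$ of any non-empty $\cP_*$ it is at least $99\cL/1600$, and over those of any one kind it is $\gg\cL$. We multiply $g(p)$ on each of these sets in turn by a constant slightly larger or smaller than $1$, and apply the bound above. This shows that the sum of $t^{j(n)}$ over unsuitable $n\in\cN(X)$ is $\ll X(\log X)^{\lambda-1-c}$ for some $c>0$. So the unsuitable $n$ may be discarded in (iii).
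\end{proof}

\subsection{A Chebotarev theorem for almost all integers}
We cover $(X_0,X]$ by $O((\log X)^2)$ consecutive intervals of the form $I=(P,P+P/\log X]$, starting from $P=X_0$. We write $|I|$ for the length of $I$.

Consider the non-trivial irreducible Artin characters $\chi$ of $G_\Q$ whose representation has as image a $2$-group of order at most $b=2[F:\Q]$. Write $\chi(p)=\chi(\Frob_p)$, with $\chi(p)=0$ at ramified primes. Let $q(\chi)$ be the product of the ramified primes outside $\Sigma$. We call $\chi$ \emph{exceptional} if, for one of our intervals,
\begin{equation}\label{exc}
\Big|\sum_{p\in I}\chi(p)\Big|>|I|(\log X)^{-20}.
\end{equation}
An integer is \emph{regular} if it is not divisible by $q(\chi)$ for any exceptional $\chi$. Divisors of a regular integer are regular.

\begin{lem}\label{regular}
All but $O(X(\log X)^{-4})$ positive integers $n\le X$ are regular.
\end{lem}
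\begin{proof}
Fix $I$ and $2\le Q\le X$. Suppose that $R$ characters with $q(\chi)\le Q$ satisfy \eqref{exc} for $I$. Redefine $\chi(p)=0$ for $p\le(2b)^2$, and extend $\chi$ completely multiplicatively.

For $\chi\ne\chi'$, the function $L(s,\chi\otimes\overline{\chi'})$ is entire, because $2$-groups are monomial. Its conductor is $\ll Q^{O(1)}$. The series $\sum\chi(n)\overline{\chi'(n)}n^{-s}$ is this $L$-function times a holomorphic function that is $\ll Q^{O(1)}$ on ${\rm Re}\,s\ge3/4$. The convexity bound then gives the first of the estimates
\[\sum_n\chi(n)\overline{\chi'(n)}e^{-n/N}\ll Q^CN^{3/4},\qquad\sum_n|\chi(n)|^2e^{-n/N}\ll N(\log N)^b,\]
where $C$ is a constant. The second follows from $|\chi(p)|^2\le b$. By duality, for all complex numbers $a_n$,
\[\sum_\chi\Big|\sum_{n\le N}a_n\chi(n)\Big|^2\ll\big(N(\log N)^b+RQ^CN^{3/4}\big)\sum_n|a_n|^2.\]

We apply this to $(\sum_{p\in I}\chi(p))^k$, with $k=\lceil8C\log Q/\log P\rceil$ and $N=(2P)^k$. Here $\sum|a_n|^2\le k!P^k$, $k\ll\log X$ and $Q^C\le P^{k/8}$. Using \eqref{exc}, we find
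\[R\le(\log X)^{C_1k}\big(1+RP^{-k/8}\big)\]
for a constant $C_1$. Since $P\ge X_0$, it follows that $R\ll(\log X)^{C_1k}\ll(\log X)^{C_1}Q^{1/2}$.

Now sum over $I$ and over dyadic $Q$. If $C_2$ is large enough, the sum of $1/q(\chi)$ over exceptional $\chi$ with $(\log X)^{C_2}<q(\chi)\le X$ is $\ll(\log X)^{-4}$.

It remains to see that, for large $X$, no $\chi$ with $q(\chi)\le(\log X)^{C_2}$ is exceptional. The field of such a $\chi$ has bounded degree and discriminant at most $(\log P)^{O(1)}$. For such fields Chebotarev's theorem holds up to $2P$ with error $O(P\exp(-c\sqrt{\log P}))$. Indeed, this is the bound of \cite{LO} apart from the term of a possible exceptional zero. That zero belongs to a quadratic subfield \cite{St}, so Siegel's theorem controls it.
\end{proof}

\subsection{Boxes, cells and lines}
A \emph{box} is a set of integers
\[\{n_\flat p_1\cdots p_s:\ p_i\in P_i\},\]
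where $n_\flat$ is fixed, $P_i$ is the set of primes of a given kind in one of our intervals $I_i$, and the $I_i$ are distinct. We have $\#P_i\gg|I_i|/\log X$. We give each box its uniform probability measure. The value of $j(n)$, the suitability of $n$, and the square classes of $n$ at $\Sigma$ are all constant on a box.

A box is \emph{good} if it lies in $\cN(X)$, its elements have at most $10\cL$ prime factors, and at most a proportion $(\log X)^{-2}$ of them are irregular.

A \emph{cell} is obtained from a box by fixing all the symbols
\begin{equation}\label{symbols}
\leg\ell{p_i}\quad(\ell\mid n_\flat\text{ prime}),\qquad\leg{p_h}{p_i}\quad(h<i).
\end{equation}
A \emph{line in direction $i$} is obtained from a cell by fixing $n/p_i$. We call the line regular if $n/p_i$ is regular. In a good box, the irregular lines in any one direction have total measure at most $(\log X)^{-2}$.

\begin{lem}\label{boxes}
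The good boxes are disjoint, and they cover all but $O(X\cL/\log X)$ elements of $\cN(X)$. In a good box, the joint distribution of the symbols \eqref{symbols} is within $O(1/\log X)$ of the uniform one in total variation. A regular line in direction $i$ has $\gg|I_i|(\log X)^{-8}$ elements.
\end{lem}
\begin{proof}
The sum of $1/p$ over one interval is at most $2/\log X$. So $O(X\cL/\log X)$ integers $n\le X$ have two prime factors in the same interval. Since $\sum_{n\le X}2^{\omega(n)}\ll X\log X$, only $O(X/\log X)$ have $\omega(n)>10\cL$. Every other $n\in\cN(X)$ lies in a unique box. That box lies in $\cN(X)$ unless $X-n\ll X\cL/\log X$. By Lemma \ref{regular}, the boxes in $\cN(X)$ with too many irregular elements have total size $O(X(\log X)^{-2})$. This proves the first assertion.

Let $n_0$ be a regular square-free integer, prime to $\Sigma$ and to the primes of $I_i$, with $\omega(n_0)\le10\cL$. Then $2^{\omega(n_0)}\le(\log X)^7$. We detect the kind by characters of $\Gal(F/\Q)$, and the symbols $\leg\ell p$ for $\ell\mid n_0$ by quadratic characters. By regularity, each of the $2^{\omega(n_0)}$ patterns of symbols is taken by
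\[2^{-\omega(n_0)}\#P_i+O\big(|I_i|(\log X)^{-20}\big)\]
primes $p\in P_i$. Taking $n_0=n/p_i$ gives the last assertion. Taking $n_0=n_\flat p_1\cdots p_{i-1}$ for $i=1,\dots,s$ gives the second, since each step costs $O((\log X)^{-2})$ in total variation.
\end{proof}

\section{The second descent for the quadratic twists}

In this section $d=n$ runs over a good box on which $C_n$ is locally soluble.

\subsection{The upper bound}
On a line whose direction lies in $\cP_+\cup\cP_a$, the primes $p_i$ form a set $Y$ to which Proposition \ref{variation} applies, with $d_0=n/p_i$. Let $Z$ be the group defined there, and let $B$ be its intersection with the image of $\iota$. Thus $B$ is the image under $\iota$ of the elements of $S$ with even valuation at $p_i$.

\begin{prop}\label{line}
On such a line, the restriction of $\langle\ ,\ \rangle_n$ to $B\times B$ is constant. Suppose that the line is regular, and let $x\in Z$ with $\nu(x)\ne1$. Then the distribution of $\langle x,\cdot\rangle_n\in{\rm Hom}(B,\F_2)$ is within $O((\log X)^{-2})$ of the uniform one in total variation.
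\end{prop}
\begin{proof}
The first assertion is the case $c=1$ of Proposition \ref{variation}. For the second, note that $|B|\ll(\log X)^7$. By Fourier inversion, it is enough to show that $(-1)^{\langle x,\iota(\beta)\rangle_n}$ has mean $O((\log X)^{-12})$ on the line, for each non-zero $\iota(\beta)\in B$. Up to a constant sign, this function is $(-1)^{\gamma(\Frob_p)}$.

By \eqref{gamma}, the triple $(\chi_c,\chi_\beta,\gamma)$ defines a homomorphism from $G_{\Sigma_0}$ to the unitriangular $3\times3$ matrices over $\F_2$. These form a dihedral group of order $8$. Composing with its two-dimensional irreducible representation gives an Artin representation $\rho$, and
\[{\rm tr}\,\rho(\Frob_p)=2(-1)^{\gamma(\Frob_p)}\qquad(p\in Y).\]

Both $\chi_c$ and $\chi_\beta$ are non-zero, so there is a $g$ with $\chi_c(g)=\chi_\beta(g)=1$. Then $\rho(g^2)=-1$. It follows that $\rho\otimes\psi$ has no trivial constituent, for any real Dirichlet character $\psi$.

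On the primes of $I_i$, the indicator function of $Y$ is an average of real characters unramified outside $\Sigma_0$, taken with signs. By regularity, the sum of $(-1)^{\gamma(\Frob_p)}$ over $Y$ is therefore $O(|I_i|(\log X)^{-20})$. The lower bound for $\#Y$ in Lemma \ref{boxes} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}{\rm(i)}]
By Lemma \ref{local}, a locally soluble twist has $d=d_\Sigma n$, where $n\in\cN(X)$ and $d_\Sigma$ is one of the finitely many square-free $\Sigma$-units. Replacing $f$ by $d_\Sigma f$, we may assume that $d=n$. By Lemmas \ref{count}(ii) and \ref{boxes}, it is enough to consider good boxes that have a direction in $\cP_+$.

On a regular line in that direction we have $\alpha\in Z$ and $\nu(\alpha)=m\neq1$. By \eqref{cassels}, $|B|\ge|S|/4\gg2^{j(n)}$. If $[C_n]\in2\Sha(E^{(n)})$, then $\langle\alpha,B\rangle_n=0$. By Proposition \ref{line}, this has probability
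\[\ll\min(1,2^{-j(n)})+(\log X)^{-2}\]
in the box. Summing over the boxes with Lemma \ref{count}(ii) gives the result.
\end{proof}

\subsection{The isogeny Selmer groups}
We write each element of $S$ or $S'$ as a $\Sigma$-unit times a product of prime factors of $n$. We identify such classes for different $n$ in a box by matching the primes $p_i$. By Lemma \ref{table} and quadratic reciprocity, $S$ and $S'$ are then constant on each cell. So is the subgroup $U\subset S$ of classes with even valuation at every large prime of $\cP_+$.

\begin{prop}\label{selmer}
In a good box of suitable integers, $S'=\langle\Delta',m\rangle$ with probability $1-O(2^{-j(n)})-o(1)$. With probability $1-o(1)$, we have $U\subset\langle\Delta,m\rangle$ in type I, and $\dim U\le\cL/50$ in type II.
\end{prop}
\begin{proof}
By Lemma \ref{boxes}, we may treat the symbols \eqref{symbols} as independent and uniform. For a class $\beta$, let $R$ be the set of prime factors of $n$ that divide it, and let $R^c$ be the set of the others. By Lemma \ref{table}, we have the following necessary conditions.
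\begin{itemize}
\item If $\beta\in S'$, then $R\subset\cP_0\cup\cP_-$, and $\beta$ passes a test at each prime factor of $n$ in $\cP_0\cup\cP_+$.
\item If $\beta\in U$, then $R$ consists of primes of $\cP_0$ and small primes of $\cP_+$, and $\beta$ passes a test at each prime factor of $n$ in $\cP_0\cup\cP_-$.
\end{itemize}
The test at $p\in R^c$ is that $\beta$ be a square in $\Q_p$. The test at $p\in R$ is that $\pm u_pn\beta$ be a square. In both cases it prescribes the product of the symbols $\leg\ell p$, where $\ell$ runs over the part of the partition $R\sqcup R^c$ that does not contain $p$. For both groups, $R^c$ contains a large prime of $\cP_+$. We distinguish three cases.

Suppose first that $R$ contains a large prime. Join $\ell\in R$ to $p\in R^c$ whenever at least one of them is large. This graph is connected, and its edges carry independent uniform signs. Each test prescribes the product of the signs at one vertex. In a connected graph these products satisfy only one relation, so $k$ tests are passed with probability at most $2^{1-k}$. The expected number of such classes is therefore $\ll2^{-j(n)}$ for $S'$, and $\ll2^{\omega(n_\flat)-\omega_-(n)}$ for $U$.

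Suppose next that $R$ is non-empty and contains only small primes. There are $O(2^{\cL/100})$ such classes. The tests at large primes are independent, and there are at least $\cL/20$ of them. So the expected number of such classes in either group is $o(1)$.

Suppose finally that $R$ is empty. Every kind occurs in $n$. So if $\beta\in S'$, then $\beta$ is a square at every prime of $\cP_0\cup\cP_+$. The Frobenius elements of these primes generate $\Gal(F/\Q(\sqrt{\Delta'},\sqrt m))$, so $\beta\in\langle\Delta',m\rangle$. If $\beta\in U$, then $\beta$ is a square at every prime outside $\Sigma$ that splits completely in $L$, so $\beta\in\langle\Delta,m\rangle$.

The group $S'$ always contains $\nu(\tau_n)=\Delta'$ and $\nu(\alpha)=m$. The quantity $2^{\omega(n_\flat)-\omega_-(n)}$ is $o(1)$ in type I, and at most $2^{\cL/100}$ in type II. The proposition now follows from Markov's inequality.
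\end{proof}

\subsection{The lower bound}
On a cell, put $\bar S=S/\langle\Delta\rangle$ and $\bar U=U/\langle\Delta\rangle$. Let $\Phi_n$ be the alternating form on $\bar S$ given by
\[\Phi_n(\beta,\beta')=\langle\iota(\beta),\iota(\beta')\rangle_n.\]
Let $H$ be the group of alternating forms on $\bar S$ that vanish on $\bar U\times\bar U$.

\begin{prop}\label{uniform}
On average over the cells of a good box, weighted by their sizes, the distribution of $\Phi_n$ is within $O(1/\log X)$ in total variation of a distribution invariant under translation by $H$.
\end{prop}
\begin{proof}
For each direction $i$ in $\cP_+$, let $e_i:\bar S\to\F_2$ be the valuation at $p_i$. Let $H_i=e_i\wedge\bar S^\vee$, the group of alternating forms that vanish on $\ker e_i\times\ker e_i$. The $e_i$ span the annihilator of $\bar U$, so $H=\sum_iH_i$.

Suppose that $e_i\ne0$, and choose $\beta\in S$ with $e_i(\beta)=1$. By \eqref{tau}, the Selmer class
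\[x=\iota(\beta)+\tau_n=\tau_1+\iota(\beta n)\]
is constant along each line in direction $i$. It is unramified at $p_i$, so it lies in $Z$ by Lemma \ref{local}. Moreover $\nu(x)=\Delta'\ne1$.

Since $\tau_n$ is in the kernel of the pairing, $\Phi_n(\beta,\cdot)=\langle x,\iota(\cdot)\rangle_n$. Also $B=\iota(\ker e_i)$. So by Proposition \ref{line}, on a regular line $\Phi_n$ is uniformly distributed in a coset of $H_i$, up to an error $O((\log X)^{-2})$.

Let $\mu$ be the distribution of $\Phi_n$ on a cell, and let $A_i$ be the operator that averages over $H_i$. We have shown that $\|\mu-A_i\mu\|$ is $O((\log X)^{-2})$ on average over the cells. The $A_i$ commute and do not increase total variation. Hence $\|\mu-(\prod_iA_i)\mu\|\le\sum_i\|\mu-A_i\mu\|$. There are at most $10\cL$ terms, and $(\prod_iA_i)\mu$ is invariant under $H$.
\end{proof}

\begin{lem}\label{linear}
Let $M$ be an $\F_2$-vector space of even dimension, and let $M_0$ be a subspace with $2\dim M_0\le\dim M$. Among the alternating forms on $M$ with a given restriction to $M_0$, a proportion at least $1/10$ are non-degenerate.
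\end{lem}
\begin{proof}
Choose a complement $M_1$ of $M_0$. Write $M_0$ as the sum of its radical and a non-degenerate subspace $M_2$. Fix the values of the form on $M_2\times M_1$, and pass to the orthogonal complement of $M_2$. This shifts the remaining free entries by constants. So we may assume that the form vanishes on $M_0$.

The block $M_0\times M_1$ has rank $\dim M_0$ with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. In that case the form is non-degenerate if and only if its restriction to $M_0^\perp\cap M_1$ is. This restriction is a uniform alternating form on a space of even dimension. It is non-degenerate with probability at least $\prod_{i\ge1}(1-2^{1-2i})>2/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}{\rm(ii)}]
By (Par), after multiplying $f$ by a constant and then choosing $\Sigma$, we may assume that $C_1$ is locally soluble and that $E$ has root number $-1$. For $n\in\cN_1(X)$, the curve $C_n$ is then locally soluble, and $E^{(n)}$ has root number $-1$. By the $2$-parity theorem \cite{Mon}, the corank of $\Sel_{2^\infty}(E^{(n)})$ is odd. Equivalently, $\Sel_2(E^{(n)})/\langle\tau_n\rangle$ has odd dimension. We work in a good box of suitable integers in $\cN_1(X)$, and put $r=\dim\bar S$.

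\smallskip
\emph{Type I.} Fix a large even integer $J$, and suppose that $j(n)=J$ on the box. By Proposition \ref{selmer}, with probability at least $1/2$ we have $S'=\langle\Delta',m\rangle$ and $\dim\bar U\le1$. On such a cell, \eqref{seq} gives
\[\Sel_2(E^{(n)})=\iota(S)\oplus\langle\alpha\rangle\oplus\langle\tau_n\rangle.\]
So $r$ is even, and $r=J+O(1)$ by \eqref{cassels}. The group $H$ consists of all alternating forms on $\bar S$. By Proposition \ref{uniform} and Lemma \ref{linear}, the event that $n$ lies in such a cell and $\Phi_n$ is non-degenerate has probability at least $1/20-o(1)$.

Now choose a direction in $\cP_a$. For this direction $B=\iota(S)$, by Lemma \ref{table}. By Proposition \ref{line}, the event just described is a union of lines in this direction. On each regular one, $\langle\alpha,\iota(S)\rangle_n=0$ with probability $2^{-r}+o(1)$. When this happens, $\alpha,\tau_n$ is a basis of the kernel of $\langle\ ,\ \rangle_n$.

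Thus Lemma \ref{criterion} applies to a proportion $\gg_J1$ of the box. By Lemmas \ref{count}(iii) and \ref{boxes}, the boxes considered have total size $\gg_J\Theta(X)$.

\smallskip
\emph{Type II.} Here $j(n)\ge\cL/20$. By Proposition \ref{selmer}, with probability $1-o(1)$ we have $S'=\langle m\rangle$ and $\dim U\le\cL/50$. On such a cell,
\[\Sel_2(E^{(n)})=\iota(S)\oplus\langle\tau_n\rangle.\]
So $r$ is odd, and $r=j(n)+O(1)$.

Since $\nu(\alpha+\tau_1)=1$, we have $\alpha+\tau_1=\iota(a)$ for a $\Sigma$-unit $a$. Hence $\alpha+\tau_n=\iota(\beta_0)$ with $\beta_0=an$, and $\beta_0$ is constant on the cell under our identification. Choose a direction $i$ in $\cP_+$, and put $M=\ker e_i$. Then $\bar S=M\oplus\langle\beta_0\rangle$ and $\bar U\subset M$. For large $X$ we have $2\dim\bar U\le\dim M$.

Let $\Phi$ be uniform in a coset of $H$. The functional $\Phi(\beta_0,\cdot)$ on $M$ is uniform, and it is independent of the restriction of $\Phi$ to $M$. It vanishes with probability $2^{1-r}$. By Lemma \ref{linear}, the restriction of $\Phi$ to $M$ is non-degenerate with probability at least $1/10$. When both hold for $\Phi_n$, its kernel is $\langle\beta_0\rangle$, and so $\alpha,\tau_n$ is a basis of the kernel of $\langle\ ,\ \rangle_n$.

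By Proposition \ref{uniform}, Lemma \ref{criterion} therefore applies to a proportion at least $c\,2^{-j(n)}-O(1/\log X)$ of the box, for a constant $c>0$. Summing over the boxes with Lemmas \ref{count}(iii) and \ref{boxes}, we obtain $\gg\Theta(X)$ twists.
\end{proof}

Corollary \ref{cor} follows, since $N_f^{\rm loc}(X)\asymp X(\log X)^{-5/8}$. For the latter, apply Lemmas \ref{local} and \ref{count}(i) after multiplying $f$ by its leading coefficient, which makes $C_1$ soluble.

\section{Applications}\label{examples}

\subsection{Quartics with a real root}
The parity condition can be checked with an auxiliary prime satisfying the Heegner hypothesis, as in Birch's lemma.

\begin{prop}\label{realroot}
If $f$ has a real root, then {\rm(Par)} holds.
\end{prop}
\begin{proof}
We may assume that $C_1$ has a rational point. Choose $p\notin\Sigma$ whose Frobenius in $F$ is a complex conjugation. This fixes a root of $f$, so $p\in\cP$. Also $-p$ is a square at every finite place of $\Sigma$. Since $f$ takes both signs on $\mathbb R$, the curve $C_{-p}$ is locally soluble by Lemma \ref{local}. Every bad prime of $E$ splits in $\Q(\sqrt{-p})$, so $E$ and $E^{(-p)}$ have opposite root numbers.
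\end{proof}

\subsection{Examples}
Let $r_1,r_2$ be the roots of $q$, and let $r_3,r_4$ be those of $\bar q$. Put
\[\theta_1=r_1r_2+r_3r_4,\qquad\theta_2=r_1r_3+r_2r_4,\qquad\theta_3=r_1r_4+r_2r_3.\]
Then $E$ is a quadratic twist of $y^2=\prod_i(x-\theta_i)$, and $T$ corresponds to $\theta_1$. So, modulo squares,
\[\Delta'=(\theta_1-\theta_2)(\theta_1-\theta_3)={\rm Res}(q,\bar q).\]

If $f$ is even, then $q=x^2-s$ with $\Q(s)=\Q(\sqrt m)$. The resultant is $(s-\bar s)^2$, so $f$ is of type II. In particular, Theorem \ref{main1} applies to the family of the Lind--Reichardt curve $2y^2=x^4-17$, and gives
\[\#\{|d|\le X\text{ square-free}:\ dy^2=x^4-17\text{ is soluble in }\Q\}\asymp\frac X{(\log X)^{3/4}}.\]

For an example of type I, take $q=x^2-2+\sqrt2(x+1)$, so that
\[f=x^4-6x^2-4x+2.\]
This polynomial is Eisenstein at $2$ and has real roots. Modulo squares, $m=2$, $\Delta=17$ and $\Delta'=-2$. So $f$ is dihedral of type I, and it satisfies (Par). By Theorem \ref{main1}, the number of square-free $d$ with $|d|\le X$ that occur as the square-free part of $f(x)$, for some $x\in\Q$, has exact order
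\[\frac X{(\log X)^{(13-2\sqrt2)/16}\sqrt{\log\log X}}.\]

\end{document}
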